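# Endotrivial modules for finite unipotent group schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Carlson and Thévenaz classified the torsion endotrivial modules of a finite $p$-group. We compute the whole group of endotrivial modules for every finite unipotent group scheme. For odd $p$, their vanishing and detection theorems extend to this generality. For $p=2$ we determine the torsion and show that, in contrast to finite groups, it occurs in arbitrarily large rank. We also prove that the group of endotrivial modules of every finite group scheme is finitely generated, which answers a question of Carlson and Nakano.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$, and $G$ a finite group scheme with group algebra $kG$. All modules are finite-dimensional. A module $M$ is *endotrivial* if $M\otimes M^*\cong k\oplus(\text{projective})$. The stable isomorphism classes of such modules form a group $T(G)$ under tensor product.

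Call $E$ *elementary of rank $r$* if $kE\cong k[x_1,\dots,x_r]/(x_1^p,\dots,x_r^p)$ as an algebra. Finite $p$-groups are exactly the constant finite unipotent group schemes.

### Previous results

For a $p$-group $G$ that is not cyclic, quaternion or semidihedral, Carlson and Thévenaz [CT1] proved that $T(G)$ is torsion-free and is detected on elementary subgroups of rank 2. They found generators in [CT2]. Dade [Da] had treated abelian $p$-groups, and Puig [Pu] had proved finite generation.

For non-constant unipotent group schemes, the strongest results I know are the following.

* Carlson and Nakano showed that $\Omega k$ generates $T(G)$ if $G$ is commutative, or satisfies three special hypotheses on generators and $p$-points [CN1, Lemma 3.3, Theorem 4.6].
* The same holds for $G$ infinitesimal of height one. This is due to Benson and Carlson for $p\ge5$ [BC], and to Chang and Farnsteiner for $p\ge3$ [CF].
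* The graded analogue of $T(G)$ is known for the subalgebras $\mathcal A(n)$ of the mod 2 Steenrod algebra [AP, BR, PY]. The Joker over $\mathcal A(1)$ has order 2.

For arbitrary finite group schemes, there are finitely many endotrivial modules of each dimension [CN2, Theorem 2.4]. Finite generation of $T(G)$ is posed as an open problem in [CN1, CN2].

### New results

Let $G$ be unipotent of order greater than $p$. Choose a central subgroup $Z$ of order $p$, so that $Z\cong\alpha_p$ or $\mathbb Z/p$ and $kZ=k[t]/(t^p)$. Put $Q=G/Z$, and let $X$ be the space of closed points of $\operatorname{Proj}H^*(Q,k)$. For a $G$-module $M$, the $Q$-module
$$\overline M=t^{p-1}M$$
has a support in $X$. Put
$$X_j=\operatorname{supp}\overline{\Omega^{2p^j}k}\qquad(j\ge0).$$

We will see that $X_0\supseteq X_1\supseteq\cdots$. This chain stabilises at the set $X_\infty$ of lines in the image of the map $V(G)\to V(Q)$ of affine cohomology varieties. Define the *period* of $\xi\in X$ by
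$$n_\xi=\min\{2p^j:\xi\notin X_j\}\quad(\xi\notin X_\infty),\qquad n_\xi=0\quad(\xi\in X_\infty).$$
Let $\Gamma\subseteq\prod_{\xi\in X}\mathbb Z/n_\xi$ be the group of families that are represented by a single integer on some Zariski neighbourhood of each point.

**Theorem A.** *For every endotrivial $M$ and every $\xi\in X$ there is an integer $d$ with $\xi\notin\operatorname{supp}\overline{\Omega^{-d}M}$. Its class $\deg_\xi M\in\mathbb Z/n_\xi$ is unique, and*
$$\deg:T(G)\longrightarrow\Gamma$$
*is an isomorphism. For each connected component $C$ of each $X_j$ there is an endotrivial module $M_{j,C}$ of degree $2p^j$ on $C$ and $0$ elsewhere. Finitely many of these, together with $\Omega k$, generate $T(G)$. The rank of $T(G)$ is the number of connected components of $X_\infty$.*

Let $q\in H^2(Q,k)$ be the class of the extension $G$, pushed out along an embedding $Z\to\mathbb G_a$. For $p=2$ we also prove
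$$X_j=\{q_0=\dots=q_j=0\},\qquad q_0=q,\quad q_{i+1}=\mathrm{Sq}^{2^i}q_i. \tag{1}$$

For example, for the quaternion group $Q_8$ we have $X=\mathbb P^1$. Two points have period 4 and all others have period 2. So $\Gamma=\{(a,b)\in(\mathbb Z/4)^2:a\equiv b \bmod 2\}$, which is the known group $\mathbb Z/4\oplus\mathbb Z/2$.

Call a central extension of $E$ by $\alpha_2$ a *Joker group* if $|E|\ge4$ and its class in $H^2(E,k)$ is $\lambda m$, where $\lambda:E\to\alpha_2$ is surjective and $m:E\to\mathbb G_a$ is injective. For $r\geq2$, an example is
$$J_r=\{(x,y):x^{2^r}=y^2=0\},\qquad (x,y)(x',y')=(x+x',\ y+y'+x^{2^{r-1}}x').$$
It has an elementary subgroup of rank $r$, and $kJ_2=k\otimes\mathcal A(1)$.

**Theorem B.** *Let $G$ be a finite unipotent group scheme such that $kG$ is not of the form $k[x]/(x^{p^n})$. The torsion subgroup of $T(G)$ is the kernel of restriction to the elementary subgroups of rank 2. Moreover:*

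1. *If $p$ is odd, $T(G)$ is torsion-free.*
2. *If $p=2$ and $G$ is not constant, choose $Z\cong\alpha_2$. Then the torsion subgroup is $(\mathbb Z/2)^a$, where $a$ is the number of points that, for some $j\ge 0$, are isolated in $X_j$ and do not lie in $X_{j+1}$. If $a>0$, then $G$ contains a Joker group.*
3. *$T(J_r)\cong\mathbb Z\oplus\mathbb Z/2$ for every $r\ge2$.*

In the excluded case, $T(G)$ is generated by $\Omega k$ and has order at most 2.

**Theorem C.** *For every finite group scheme $G$ over a field of characteristic $p$, the group $T(G)$ is finitely generated.*

The new content concerns non-constant group schemes. The constant case of Theorem B(1) is quoted from [CT1]; the main theorems of [CT1, CT2] are not used otherwise. The idea of studying the support of $\overline M$ comes from [CT1]. Lemmas 3.2(b) and 5.1 adapt arguments from §9 and §5 of that paper. The main new step is Theorem 4.1.

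## 2. Quoted facts

For a finite group scheme $H$, let $V(H)$ be its affine cohomology variety and $\Pi(H)$ the set of lines in it. We use the following properties of supports [FP1, FP2]; for (S4) see [Ba].

**(S1)** The support of a module is closed. It is empty exactly for projective modules, and is unchanged by duality and $\Omega$. We have $\operatorname{supp}(Y\otimes Y')=\operatorname{supp}Y\cap\operatorname{supp}Y'$. In a short exact sequence, the support of each term lies in the union of the other two. If $p\nmid\dim Y$, then $Y$ has full support. The cone of a cohomology class $\zeta$ has support $\{\zeta=0\}$, and every closed set is a support.

**(S2)** For $E\subseteq H$, the support of $Y|_E$ is the preimage of $\operatorname{supp}Y$.

**(S3)** Every point of $\Pi(H)$ comes from a subgroup $\mathbb G_{a(r)}\times(\mathbb Z/p)^s$. These subgroups are elementary.

**(S4)** A partition of $\operatorname{supp}Y$ into two closed sets comes from a direct sum decomposition of $Y$. In particular, $\Pi(H)$ is connected.

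We also use Dade's theorem in the form [CN1, Lemma 3.3].

**(D)** If $H$ is commutative and unipotent, then $\Omega k$ generates $T(H)$. Thus $T(H)\cong\mathbb Z$ for $H$ elementary of rank at least 2.

## 3. Periods

In §§3–6, $G$, $Z$, $Q$ and $X$ are as in Theorem A. We choose $t$ with $\Delta t=t\otimes1+1\otimes t+\varepsilon\,t\otimes t$, where $\varepsilon\in\{0,1\}$. Put $\nu=t^{p-1}$. We write $M^Z$ for invariants and $M_Z=M/tM$ for coinvariants.

Let $[i]=k[t]/(t^i)$. An endotrivial module restricts to $Z$ as $[1]\oplus(\text{free})$ or $[p-1]\oplus(\text{free})$. We say it has *type* $1$ or $p-1$ accordingly. For $p=2$ the types coincide.

Call $M$ a *$Z$-permutation module* if $M|_Z$ is a sum of a trivial and a free module. For such $M$, put $\operatorname{Br}M=M^Z/\overline M$.

**Lemma 3.1.** *Let $M,N$ be $Z$-permutation modules.*

(a) *The functors $M\mapsto\overline M$ and $\operatorname{Br}$ commute with duality, and $\operatorname{Br}$ commutes with tensor products.*

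(b) *$\overline{M\otimes N}$ has a natural filtration whose factors are $\overline M\otimes\operatorname{Br}N$, $\operatorname{Br}M\otimes\overline N$, and $p$ copies of $\overline M\otimes\overline N$.*

(c) *If $\operatorname{Br}M=k$ and $\overline M$ is projective over $Q$, then $M\cong k\oplus(\text{free})$.*

*Proof.* Part (a) is checked on the $Z$-modules $k$ and $kZ$.

For (b), let $s=t\otimes1$ act on $\overline{M\otimes N}$. Then
$$\ker s=\overline M\otimes N^Z+M^Z\otimes\overline N,$$
and $s^i$ induces an isomorphism $\ker s^{i+1}/\ker s^i\cong\overline M\otimes\overline N$ for $1\le i<p$. Indeed, it suffices to check this for $M,N\in\{k,kZ\}$. If one of them is $k$, then $s=0$. If both are $kZ$, then $s$ has a single Jordan block, of size $p$. Finally, $\ker s/(\overline M\otimes\overline N)$ is the sum of the two remaining factors.

For (c), the socle of $kG$ is the socle of $\nu kG\cong kQ$. So a generator of it acts on $M$ with rank $\dim\overline M/|Q|$. Hence $M$ has a free summand of dimension $p\dim\overline M=\dim M-1$. ∎

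Suppose $M$ is endotrivial and $\dim M\equiv-1\pmod{p^2}$. Then $\dim\overline M\equiv-1\pmod p$, so $\operatorname{supp}\overline M=X$. This applies to the odd syzygies of $k$. For odd $p$ it applies to every module of type $p-1$, because $(\dim M)^2\equiv1\pmod{p^2}$. Consequently all members of
$$T^\xi=\{[M]\in T(G):\xi\notin\operatorname{supp}\overline M\}$$
have type 1. By Lemma 3.1, $T^\xi$ is a subgroup, and
$$\bigcap_{\xi\in X}T^\xi=0. \tag{2}$$

Let $n_\xi$ be the order of $\Omega k$ in $T(G)/T^\xi$, with $n_\xi=0$ for infinite order. It is even. Let $X_\infty$ be the set of lines in the image of $V(G)\to V(Q)$.

**Lemma 3.2.**

(a) *If $\xi\in X_\infty$, then $T(G)/T^\xi$ is infinite cyclic, generated by $\Omega k$.*

(b) *There is $\ell$ such that $n_\xi$ divides $2p^\ell$ for all $\xi\notin X_\infty$.*

*Proof.* By (S3), each point of $V(G)$ comes from an elementary subgroup $H$. Replacing $H$ by $HZ$, we may assume $Z\subseteq H$. Then $H/Z$ is elementary, and $kH\cong kZ\otimes k(H/Z)$ as algebras. The map $V(H)\to V(H/Z)$ is linear with kernel $V(Z)$.

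(a) The point $\xi$ comes from $\Pi(H/Z)$ for such an $H$, of rank at least 2. By (D), $M|_H$ is stably $\Omega^dk$ for some $d$. By (S2), $\Omega^{-d}M\in T^\xi$.

Now let $n\ne0$. Over $H/Z$, the support of $\overline{\Omega^nk}$ is nonempty, by (2) for $H$. It is invariant under linear changes of the generators of $k(H/Z)$, since these extend to algebra automorphisms of $kH$ fixing $t$. So it is all of $\Pi(H/Z)$, and $\Omega^nk\notin T^\xi$.

(b) By [FS], $H^*(Z,k)$ is finite over the image $A$ of restriction from $G$. So $u^n\in A$ for some $n>0$, where $u$ spans $H^2(Z,k)$. Multiplication $Z\times G\to G$ shows that the coproduct of $H^*(Z,k)$ maps $A$ into $H^*(Z,k)\otimes A$. Let $p^\ell$ be the $p$-part of $n$. Since $u$ is primitive and $\binom n{p^\ell}\neq0$ in $k$, we get $u^{p^\ell}\in A$.

Choose a lift $\zeta:\Omega^{2p^\ell}k\to k$ of $u^{p^\ell}$, with kernel $L$. This map splits over $Z$, and $L$ is free over $Z$. Thus $\overline L=\overline{\Omega^{2p^\ell}k}$.

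Let $\xi\notin X_\infty$, and let $Y$ be a $Q$-module with support $\{\xi\}$. The affine support of $Y$ as a $G$-module maps to $0\in V(Q)$. By the first paragraph, it lies in the image of $V(Z)$. Hence $Y\otimes L$ is projective over $G$. So $Y\otimes\overline L=\overline{Y\otimes L}$ is projective over $Q$, and $\xi\notin\operatorname{supp}\overline L$. ∎

It follows that $X_j=\{\xi:n_\xi\nmid2p^j\}$, that $X_j=X_\infty$ for $j\ge\ell$, and that $n_\xi$ is the period defined in §1.

## 4. Every endotrivial module is locally a syzygy

**Theorem 4.1.** *For every $\xi\in X$, the group $T(G)/T^\xi$ is generated by $\Omega k$.*

Let $\mathcal K$ be the stable category of $Q$-modules, with shift $\Sigma$. Write $h(Y)=\widehat H^*(Q,Y)$ for Tate cohomology.

### 4.1. Two natural maps

Let $U$ be endotrivial. The kernel and cokernel of $\nu:U_Z\to U^Z$ are one-dimensional, hence trivial. This gives exact sequences
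$$0\to\overline U\to U^Z\xrightarrow{e_U}k\to0,\qquad 0\to k\xrightarrow{f_U}U_Z\xrightarrow{\nu}\overline U\to0.$$
The maps $e_U$ and $f_U$ are defined up to nonzero scalars, which we ignore. The dual of $e_U$ is $f_{U^*}$.

Let $0\to K\to P\to U\to0$ be exact with $P$ projective. The isomorphism $\nu:P_Z\to P^Z$ identifies $U_Z$ with $P^Z/\overline K$. It identifies $f_U$ with the inclusion $K^Z/\overline K\to P^Z/\overline K$. Since $P^Z$ is projective over $Q$, we get a triangle in $\mathcal K$:
$$(\Omega U)^Z\xrightarrow{e_{\Omega U}}k\xrightarrow{f_U}U_Z\longrightarrow\Sigma(\Omega U)^Z. \tag{3}$$

Define a subfunctor $I_U$ of $h$ by
$$I_U(Y)=\operatorname{im}\big(h(e_U\otimes Y):h(U^Z\otimes Y)\to h(Y)\big).$$
It depends only on the stable class of $U$. By (3),
$$I_{\Omega U}(Y)=\ker h(f_U\otimes Y). \tag{4}$$

**Lemma 4.2.** *If $M$ is endotrivial of type 1, then $e_M\otimes e_{M^*}\otimes\overline M=0$ in $\mathcal K$.*

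*Proof.* Consider inclusion followed by restriction:
$$M^Z\otimes(M^*)^Z\longrightarrow\operatorname{End}_Z(M)\longrightarrow\operatorname{End}_k(\overline M).$$
The composite is zero, since $Z$-invariant functionals vanish on $\overline M$. The middle term is $k\cdot\mathrm{id}\oplus(\text{projective})$. So in $\mathcal K$, the first map is $e_M\otimes e_{M^*}$ and the second is the coevaluation of $\overline M$. The coevaluation becomes split injective after tensoring with $\overline M$. ∎

### 4.2. The key inclusion

Put $\kappa=1$ if $p=2$, and $\kappa=2$ if $p$ is odd.

**Proposition 4.3.** *Let $U,W$ be endotrivial of type $p-1$, with $U\otimes W\cong k\oplus(\text{free})$. Put $B=\overline W$ if $p=2$, and $B=W^Z$ if $p$ is odd. Consider $\nu:W_Z\to B$. For every $Q$-module $Y$,*
$$I_U(B\otimes Y)\subseteq h(\nu\otimes Y)\big(I_{\Omega^\kappa U}(W_Z\otimes Y)\big).$$

*Proof.* The $Q$-module $D=\overline{U\otimes W}$ is projective.

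**Case $p=2$.** There is a commutative diagram
$$\begin{array}{ccccccccc}
0&\to&U^Z\otimes\overline W&\to&D&\xrightarrow{\gamma}&\overline U\otimes W_Z&\to&0\\
&&\downarrow{\scriptstyle e_U\otimes1}&&\downarrow{\scriptstyle\gamma'}&&\downarrow{\scriptstyle1\otimes\nu}\\
0&\to&\overline W&\xrightarrow{f_U\otimes1}&U_Z\otimes\overline W&\to&\overline U\otimes\overline W&\to&0
\end{array}$$
where $\gamma(t(x\otimes y))=tx\otimes[y]$ and $\gamma'(t(x\otimes y))=[x]\otimes ty$.

These maps are well defined. Indeed, the kernel of $t$ on $U\otimes W$ is spanned by $t(U\otimes W)$ and the product of the two trivial $Z$-summands, and both formulas vanish there. The top row is a complex, its first map is injective, and $\gamma$ is surjective. It is therefore exact by dimensions: if $\dim U=2a+1$ and $\dim W=2b+1$, then $\dim D=(a+1)b+a(b+1)$.

Tensor with $Y$ and apply $h$. The top connecting map is bijective, since $D$ is projective. So $I_U(\overline W\otimes Y)$ is the image of
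$$h(\overline U\otimes W_Z\otimes Y)\xrightarrow{\partial}h(W_Z\otimes Y)\xrightarrow{h(\nu\otimes Y)}h(\overline W\otimes Y),$$
where $\partial$ comes from $0\to k\to U_Z\to\overline U\to0$. By (4), $\operatorname{im}\partial=I_{\Omega U}(W_Z\otimes Y)$.

**Case $p$ odd.** Let $s=t\otimes1$. There is an exact sequence
$$0\to U^Z\otimes W^Z\to D\xrightarrow{s}D\xrightarrow{\gamma}U_Z\otimes W_Z\to0,\qquad\gamma(\nu(x\otimes y))=[x]\otimes[y]. \tag{5}$$

To verify this, we may replace $U$ and $W$ by $Z$-modules $[p-1]$ or $[p]$. Then $D\neq0$, since $p$ is odd. The kernel of $s$ on $(U\otimes W)^Z$ is the line $U^Z\otimes W^Z$. As $s$ is nilpotent, this line is also its kernel on $D$. So $D/sD$ is one-dimensional, and the surjection $U_Z\otimes W_Z\to D/sD$ induced by $\nu$ is bijective.

Choose $0\to K\xrightarrow{i}P\xrightarrow{\pi}U\to0$ with $P$ projective. We have two further exact sequences:
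$$0\to W_Z\xrightarrow{f_K\otimes1}K_Z\otimes W_Z\to P_Z\otimes W_Z\to U_Z\otimes W_Z\to0, \tag{6}$$
$$0\to C\to(P\otimes W)_Z\oplus(K\otimes W)_Z\xrightarrow{(x,y)\mapsto sx-iy}(P\otimes W)_Z\to U_Z\otimes W_Z\to0. \tag{7}$$
Here $C$ is defined as the kernel.

Sequence (7) maps to (5) by $(x,y)\mapsto\nu\pi x$ and $x\mapsto\nu\pi x$ on the two middle terms. It maps to (6) by $(x,y)\mapsto-[y]$ and $x\mapsto[x]$. Both maps are the identity on $U_Z\otimes W_Z$. Let $\phi:C\to U^Z\otimes W^Z$ and $\psi:C\to W_Z$ be the induced maps. We claim that, up to a nonzero scalar,
$$(e_U\otimes1)\phi=\nu\psi. \tag{8}$$

Over $Z$, the sequence $K\to P\to U$ is the direct sum of $k\nu\to kZ\to[p-1]$ and a split sequence of free modules. Both sides of (8) vanish on the contribution of the latter.

For the former, write $x=[1\otimes w]$ and $y=[\nu\otimes w']$. The antipode $S$ satisfies $S(t)=-t(1+\varepsilon t)^{-1}$ and $S(\nu)=\nu$. So $(x,y)\in C$ means $S(t)w=\nu w'$. This gives $t^2w=0$, and then $tw=-\nu w'$. Therefore, in $[p-1]\otimes W$,
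$$\phi(x,y)=(\Delta t)^{p-1}(1\otimes w)=-t^{p-2}\otimes tw=t^{p-2}\otimes\nu w'.$$
Also $\psi(x,y)=-[w']$. This proves (8).

Since $D$ is projective, there is a map from (5) to (7) over the identity of $U_Z\otimes W_Z$. Let $\theta:U^Z\otimes W^Z\to C$ be its first component. The comparison theorem for projective resolutions gives $\phi\theta=\mathrm{id}$ in $\mathcal K$. Also $(f_K\otimes1)\psi\theta$ factors through $D$. Thus in $\mathcal K$,
$$e_U\otimes1=\nu\circ\psi\theta,\qquad(f_K\otimes1)\circ\psi\theta=0.$$
Tensor with $Y$, apply $h$, and use (4) for $K$. ∎

### 4.3. A tower

For a complex $C$ of projective $Q$-modules, put $R_n(C)=\Sigma^{-n}\ker d^n$. The maps $\Sigma\ker d^{n-1}\cong\operatorname{im}d^{n-1}\subseteq\ker d^n$ give a tower
$$\cdots\to R_{n-1}(C)\to R_n(C)\to\cdots$$
in $\mathcal K$. It is functorial for homotopy classes of chain maps.

For an endotrivial module $W$, choose a complete resolution $P^\bullet$ with cycles $W_n$ and $W_0=W$. Thus $W_n$ is stably $\Omega^{-n}W$. Put $R_n(W)=R_n((P^\bullet)^Z)$. In $(P^\bullet)^Z$ we have
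$$\ker d^n=W_n^Z,\qquad\operatorname{im}d^{n-1}=\overline{W_n},\qquad\operatorname{coker}d^{n-2}\cong(W_n)_Z.$$
Consequently
$$\big((W_n)_Z\xrightarrow{\nu}\overline{W_n}\to W_n^Z\big)\ \cong\ \Sigma^n\big(R_{n-2}(W)\to R_{n-1}(W)\to R_n(W)\big). \tag{9}$$

**Lemma 4.4.** *Suppose $N=n_\xi>0$ and $\operatorname{supp}Y\subseteq\{\xi\}$. For every endotrivial $W$:*

(a) *$I_{\Omega^NW}(Y)\subseteq I_W(Y)$;*

(b) *$R_n(W)\otimes Y\to R_{n+N}(W)\otimes Y$ is zero for every $n$.*

*Proof.* Put $L=\Omega^{-N}k$. It has type 1, and $\overline L\otimes Y$ is projective. So $e_L\otimes Y$ is an isomorphism in $\mathcal K$.

(a) For any endotrivial $U$, the map $e_{L\otimes U}$ restricts to $e_L\otimes e_U$ on $L^Z\otimes U^Z$. Hence $I_U(Y)\subseteq I_{L\otimes U}(Y)$. Take $U=\Omega^NW$.

(b) Replacing $W$ by $W_n$, we may assume $n=0$. Let $F^\bullet$ be a complete resolution of $k$. The chain map $(F^\bullet)^Z\otimes W^Z\to(F^\bullet\otimes W)^Z$ induces a map of towers $R_i(k)\otimes W^Z\to R_i(W)$. It is an isomorphism for $i=0$. So $R_0(W)\to R_N(W)$ factors through $R_{N-1}(k)\otimes W^Z$. This is a shift of $\overline L\otimes W^Z$, which vanishes in $\mathcal K$ after tensoring with $Y$. ∎

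### 4.4. Proof of Theorem 4.1

By Lemma 3.2 we may assume $N=n_\xi>0$. Suppose, for a contradiction, that no $\Omega^nM$ lies in $T^\xi$. Then the same holds for $M^*$. We may assume that $M$ has type 1.

**Claim.** *If $U$ is a Heller translate of $M$ or $M^*$ of type $p-1$, then $e_U\otimes Y=0$ in $\mathcal K$ for some $Y$ with support $\{\xi\}$.*

Put $I_i=I_{\Omega^{\kappa i}U}$. Put $B_i=R_{i-1}(U^*)$ if $p=2$, and $B_i=R_{2i}(U^*)$ if $p$ is odd. Let $\nu_i:B_{i-1}\to B_i$ be the tower map. By (9) and our assumption, $\xi\in\operatorname{supp}B_i$ for all $i$. Proposition 4.3 and (9) give, for all $i$ and $Y$,
$$I_i(B_i\otimes Y)\ \subseteq\ h(\nu_i\otimes Y)\big(I_{i+1}(B_{i-1}\otimes Y)\big)\ \subseteq\ I_{i+1}(B_i\otimes Y). \tag{10}$$

Choose $Y_0$ with support $\{\xi\}$, and put $Y_1=Y_0\otimes B_{-N}\otimes\dots\otimes B_N$. It also has support $\{\xi\}$. Let $Y$ be any module of the form $Y_1\otimes Y'$. By (10) and Lemma 4.4(a),
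$$I_{-N}(Y)\subseteq I_{-N+1}(Y)\subseteq\dots\subseteq I_N(Y)\subseteq I_{-N}(Y).$$
So all these groups equal $I_0(Y)$. The same applies to each $B_i\otimes Y$.

The first inclusion in (10) now becomes
$$I_0(B_i\otimes Y)\subseteq h(\nu_i\otimes Y)\big(I_0(B_{i-1}\otimes Y)\big)\qquad(-N<i\le0).$$
Iterating, $I_0(B_0\otimes Y)$ lies in the image of $h(B_{-N}\otimes Y)$. This image is zero by Lemma 4.4(b).

Put $Y_2=B_0\otimes Y_1$. We have shown that $h(e_U\otimes Y_2\otimes Y')=0$ for every $Y'$. Take $Y'=(U^Z\otimes Y_2)^*$ and evaluate on the class of the identity of $U^Z\otimes Y_2$. This gives $e_U\otimes Y_2=0$ and proves the claim.

Apply the claim to $U=(\Omega^{-1}M)^*$ and dualise. We get $Y$ with support $\{\xi\}$ and $f_{\Omega^{-1}M}\otimes Y=0$. By (3), $e_M\otimes Y$ is a split epimorphism in $\mathcal K$.

Do the same for $M^*$, and tensor the two modules $Y$. We obtain $Y$ with support $\{\xi\}$ such that $e_M\otimes e_{M^*}\otimes Y$ is a split epimorphism. Lemma 4.2 then gives $\overline M\otimes Y=0$ in $\mathcal K$. So $M\in T^\xi$, a contradiction. ∎

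## 5. Proof of Theorem A

By Theorem 4.1, $\deg_\xi:T(G)\to T(G)/T^\xi\cong\mathbb Z/n_\xi$ is a well-defined homomorphism. The set where $\deg_\xi M\equiv d$ is the complement of $\operatorname{supp}\overline{\Omega^{-d}M}$, so it is open. Hence $\deg$ takes values in $\Gamma$. It is injective by (2).

**Lemma 5.1.** *Let $M$ be endotrivial of type 1, and let $\operatorname{supp}\overline M=C_1\sqcup C_2$ with both sets closed. There is an endotrivial $M_1$ whose degree equals that of $M$ on $C_1$ and is zero elsewhere.*

*Proof.* Write $\overline M=Y_1\oplus Y_2$ with $\operatorname{supp}Y_i=C_i$. The $G$-module $W=tM$ is free over $k[t]/(t^{p-1})$, and $t^{p-2}$ identifies $W/tW$ with $\overline M$. We first lift the projection onto $Y_1$ to an idempotent of $\operatorname{End}_G(W)$.

For $1\le i\le p-2$, the map $\operatorname{End}_Z(W/t^{i+1}W)\to\operatorname{End}_Z(W/t^iW)$ is a $Q$-equivariant surjection of algebras. Its kernel is a square-zero ideal isomorphic to $\operatorname{End}_k\overline M$. So the connecting map
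$$\partial:\operatorname{End}_G(W/t^iW)\to\operatorname{Ext}^1_Q(\overline M,\overline M)$$
is a derivation. For an idempotent $\epsilon$ lifting our projection, the identity $\partial\epsilon=\epsilon\,\partial\epsilon+(\partial\epsilon)\epsilon$ puts $\partial\epsilon$ in $\operatorname{Ext}^1(Y_1,Y_2)\oplus\operatorname{Ext}^1(Y_2,Y_1)$. This group is zero, as the supports are disjoint. So $\epsilon$ lifts, and the lift can be chosen idempotent.

Thus $W=W_1\oplus W_2$ with $t^{p-2}W_i=Y_i$. Put
$$M'=\{x\in M:tx\in W_1\},\qquad M_1=M'/Y_2.$$
Lifting bases of the $W_i$, we can write $M|_Z=k\oplus F_1\oplus F_2$ with $F_i$ free and $tF_i=W_i$. Then $M'|_Z=k\oplus F_1\oplus Y_2$ and $M_1|_Z\cong k\oplus F_1$. In particular, $\overline{M_1}\cong Y_1$ and $\operatorname{Br}M_1=k$.

After applying $\overline{(-)}$ or $\operatorname{Br}$, the maps $M\leftarrow M'\to M_1$ have kernels and cokernels $0$ or $Y_2$. By Lemma 3.1(a,b), the modules
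$$\overline{M_1\otimes M_1^*},\qquad\overline{M_1\otimes M^*},\qquad\overline{M\otimes M^*}$$
therefore have the same support outside $C_2$. The last one is projective, so the first two are supported in $C_2$.

By Lemma 3.1(b), the first is also supported in $C_1$, so it is projective. Lemma 3.1(c) shows that $M_1$ is endotrivial. Its degree is as stated, since $\overline{M_1}$ is supported in $C_1$ and $\overline{M_1\otimes M^*}$ in $C_2$. ∎

Applying the lemma to $\Omega^{2p^j}k$ gives the modules $M_{j,C}$. We show that their degrees for $j\le\ell$, together with $\deg\Omega k=1$, generate $\Gamma$.

Let $d\in\Gamma$. All periods are even and $X$ is connected, so $d\bmod2$ is constant. Subtracting $1$ if necessary, we may assume every $d_\xi$ is even.

Suppose inductively that every $d_\xi$ is divisible by $2p^j$. Then $d$ vanishes outside $X_j$. On $X_j$ all periods are divisible by $2p^{j+1}$, so $d/(2p^j)\bmod p$ is a well-defined locally constant function there. Subtracting a combination of the $\deg M_{j,C}$ makes every $d_\xi$ divisible by $2p^{j+1}$.

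At $j=\ell$, we are left with a family that vanishes outside $X_\ell=X_\infty$ and is a locally constant function $X_\infty\to2p^\ell\mathbb Z$. It is a combination of the $\deg M_{\ell,C}$.

So $\deg$ is an isomorphism and $T(G)$ is finitely generated. An element is torsion exactly when its degree vanishes on $X_\infty$. The modules $M_{\ell,C}$ then give the rank formula. ∎

**Remark.** Let $Z\subsetneq H\subseteq G$. By (S2), the periods, degrees and sets $X_j$ for $H$ are the pullbacks of those for $G$ along $\Pi(H/Z)\to X$.

**Corollary 5.2.** *Let $\mathfrak g$ be a $p$-nilpotent restricted Lie algebra, for any prime $p$. Let $z\neq0$ be central with $z^{[p]}=0$. Suppose that $\{[x]\in\mathbb P(\mathfrak g/kz):x^{[p]}=0\}$ has $c\ge1$ connected components. Then*
$$T(\mathfrak g)\cong\{(d_1,\dots,d_c)\in\mathbb Z^c:d_1\equiv\dots\equiv d_c \bmod 2\}.$$

*Proof.* Here $X$ is the projectivised nullcone of $\mathfrak g/kz$ [FP1]. For $[x]\in X$, restrict to $\langle x,z\rangle$. If $x^{[p]}=0$, this subalgebra is elementary and the period is $0$. Otherwise its restricted enveloping algebra is $k[x]/(x^{p^2})$ and the period is $2$. Now apply Theorem A. ∎

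This includes the case $p=2$, which is not covered by [BC, CF].

## 6. Torsion

### 6.1. The sets $X_j$ and the extension class

Put $A=R\Gamma(Z,k)\in D^+(Q)$. View $\mathcal K$ as the quotient of $D^b(Q)$ by perfect complexes. By (9), for $n>0$ the module $\overline{\Omega^{-n}k}$ is a shift of the image of the truncation $\tau^{<n}A$. Hence
$$X_j=\operatorname{supp}\tau^{<2p^j}A.$$
The embedding $\iota:Z\to\mathbb G_a$ spans $H^1(Z,k)$ and transgresses to $\pm q$. So $\tau^{<2}A$ is a shifted cone of $q$, and $X_0=\{q=0\}$.

The Frobenius of $\mathbb G_a$ induces a semilinear ring endomorphism $\varphi$ of $H^*(Q,k)$. For $p=2$ we use Steenrod squares on the cohomology of cocommutative Hopf algebras [Ma]. They are natural, satisfy the Cartan formula, and commute with transgression. We have $\mathrm{Sq}^0=\varphi$. On $H^n$, the operation $\mathrm{Sq}^n$ is squaring, and $\mathrm{Sq}^i=0$ for $i>n$.

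*Proof of (1).* The class $\iota^{2^i}$ transgresses to $q_i$. Define $V_i$ by the triangle
$$k\to V_i\to k[-2^i]\xrightarrow{q_i}k[1].$$
Transgression gives a map $V_i\to A$ whose image in cohomology is spanned by $1$ and $\iota^{2^i}$. Since $H^*(Z,k)=k[\iota]$, multiplication gives $V_0\otimes\dots\otimes V_j\cong\tau^{<2^{j+1}}A$. Now apply (S1). ∎

**Lemma 6.1.** *Suppose $Z\cong\alpha_p$. The sets $X_j$ depend only on $Q$ and the subspace $kq\subseteq H^2(Q,k)$. In particular:*

(a) *they are invariant under automorphisms of $Q$ that preserve $kq$;*

(b) *if $q$ restricts to zero on $E\subseteq Q$, then $\Pi(E)$ maps into $X_\infty$.*

*Proof.* The pushout $\widetilde G=(G\times\mathbb G_a)/Z$ is the central extension of $Q$ by $\mathbb G_a$ with class $q$. An action of $\mathbb G_a$ is given by commuting operators $w_0=t,w_1,w_2,\dots$, with $w_i^p=0$ and almost all $w_i$ zero. So restriction identifies $G$-modules with the $\widetilde G$-modules on which $w_i=0$ for all $i\ge1$.

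This category and the functor $M\mapsto w_0^{p-1}M$ to $Q$-modules are unchanged by rescaling $\mathbb G_a$. They determine the $X_j$. For (b), compare the preimage of $E$ with $\alpha_p\times E$. ∎

### 6.2. Proof of Theorem B

A torsion element restricts trivially to elementary subgroups of rank 2, by (D). Conversely, suppose $M$ restricts trivially to all of them. By (D), it restricts trivially to every elementary subgroup of rank at least 2. The proof of Lemma 3.2(a) shows that $\deg M$ vanishes on $X_\infty$, so $M$ is torsion.

For constant $G$, part (1) is [CT1, Theorem 1.1]. From now on $G$ is not constant. Its identity component is then a nontrivial normal subgroup, so it meets the centre nontrivially. We may thus take $Z\cong\alpha_p$. Then $\varphi(q)=0$.

Note also that $\Omega^2k\not\cong k$. Otherwise a dimension count would show that the radical of $kG$ has one generator, which is the excluded case.

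Let $M$ be torsion and $\xi\in\operatorname{supp}\overline M$. By (S3), $\xi$ comes from $E=\mathbb G_{a(r)}\times(\mathbb Z/p)^s\subseteq Q$. We work over the preimage $H$ of $E$ in $G$, and write $\xi$ also for the chosen point of the projective space $\Pi(E)$. The support of $\overline M$ avoids $X_\infty$.

We recall the cohomology of $E$ [Ja, I.4]. If $p=2$, it is the symmetric algebra on $H^1=\operatorname{Hom}(E,\mathbb G_a)$. If $p$ is odd, it is $\Lambda(H^1)\otimes\operatorname{Sym}(\beta H^1)$. Here $\beta$ is the natural semilinear Bockstein, which commutes with $\varphi$.

Let $x$ be the coordinate of $\mathbb G_{a(r)}$, and put $\lambda_i=x^{p^{i-1}}$ for $1\le i\le r$. These form a basis of $H^1(\mathbb G_{a(r)},k)$. We have $\varphi\lambda_i=\lambda_{i+1}$ for $i<r$, and $\varphi\lambda_r=0$. On the cohomology of $(\mathbb Z/p)^s$, the map $\varphi$ is bijective.

If $r=0$, then $q|_E=0$, which contradicts Lemma 6.1(b). So $r\ge1$. Put $\lambda=\lambda_r$. The equation $\varphi(q)=0$ gives $m\in H^1$ and $c\in k$ with
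$$q|_E=\lambda m\quad(p=2),\qquad q|_E=\lambda m+c\,\beta\lambda\quad(p\text{ odd}).$$

In both cases $q$ vanishes on $\ker\lambda$. So the hyperplane $\Pi(\ker\lambda)\subset\Pi(E)$ lies in $X_\infty(H)$. The support of $\overline M|_E$ avoids this hyperplane, so it is finite.

Let the integer $d$ represent $\deg M$ near $\xi$. It is nonzero. Near $\xi$, the modules $\overline M$ and $\overline{\Omega^dk}$ have the same support. Hence
$$\xi\text{ is an isolated point of }X_j(H), \tag{11}$$
where $2p^j$ is the largest divisor of $d$ of that form. If $d$ is odd, we put $j=-1$ and $X_{-1}(H)=\Pi(E)$.

**Part (1).** Let $p$ be odd, and suppose first that $M$ has even degree. Then $\xi\in X_0$, so $q(\xi)=0$. Since $\lambda m$ is nilpotent and $\beta\lambda(\xi)\ne0$, we get $c=0$. By (11) and Lemma 6.1(a), $\xi$ has a finite orbit under the automorphisms of $E$ preserving $k\lambda m$.

If $r\ge2$, consider the automorphisms $x\mapsto x+\rho x^{p^{r-1}}$ of $\mathbb G_{a(r)}$, for $\rho\in k$. They send $\lambda_1$ to $\lambda_1+\rho\lambda$ and fix the other generators of $H^1$. They fix $\lambda m$, because $\lambda^2=0$. They add $\rho^p$ to the function $\beta\lambda_1/\beta\lambda$. So the orbit of $\xi$ is infinite, a contradiction.

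If $r=1$, the scalings of $\alpha_p$ preserve $k\lambda m$. The orbit of $\xi$ is infinite unless $\xi$ comes from $\Pi(\alpha_p)$. But $q$ vanishes on $\alpha_p$, so in that case $\xi\in X_\infty$. This is again a contradiction.

Thus torsion elements of even degree are trivial. If a torsion element had odd degree, $X_\infty$ would be empty. Then $\Omega^2k$ would be torsion of even degree, hence trivial, which we have excluded.

**Part (2).** Let $p=2$. The Cartan formula and $\varphi\lambda=0$ give $q_i|_E=\lambda^{2^i}\varphi^i(m)$. By (1),
$$X_i(H)=\{\lambda=0\}\cup\{m=\varphi m=\dots=\varphi^im=0\}. \tag{12}$$

The second set is a linear subspace. So by (11), the forms $m,\dots,\varphi^jm$ span the hyperplane $\xi^\perp\subset H^1$ of forms vanishing at $\xi$. If $\varphi^{j+1}m$ were in $\xi^\perp$, then all $\varphi^im$ would be, and $\xi$ would lie in $X_\infty$. Hence $\xi\notin X_{j+1}$. This means
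$$n_\xi=2^{j+2},\qquad\deg_\xi M=n_\xi/2. \tag{13}$$

If $M$ had odd degree, this would apply with $j=-1$ at every point of $X$. Then (2) would give $\Omega^2k\cong k$. So $j\ge0$.

The classes $\varphi^im$ span $H^1$, so $m:E\to\mathbb G_a$ is injective. Also $m\neq0$ vanishes at $\xi$, so $|E|\ge4$. Thus $H$ is a Joker group.

Now return to $G$. Equation (13) holds at every point of $\operatorname{supp}\overline M\subseteq X$. Since the degree is locally given by one integer, the period is locally constant on this support. So a connected component of the support is a closed subset of $X_j\setminus X_{j+1}$ for one $j$. It is a projective variety on which $q_{j+1}$ has no zero, so it is a point. Near this point, $\operatorname{supp}\overline M$ agrees with $X_j$, so the point is isolated in $X_j$.

Conversely, let $\xi$ be an isolated point of $X_j$ outside $X_{j+1}$. Then $M_{j,\{\xi\}}$ has degree $n_\xi/2$ at $\xi$ and $0$ elsewhere. By Theorem A and (13), these modules form an $\mathbb F_2$-basis of the torsion subgroup.

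**Part (3).** For $J_r$ we have $X=\mathbb P^{r-1}$ and $q=\lambda_r\lambda_1$. By (12),
$$X_j=\{\lambda_r=0\}\cup\{\lambda_1=\dots=\lambda_{j+1}=0\}\qquad(0\le j\le r-1).$$
So $X_\infty$ is a hyperplane and the rank is 1. Exactly one point is counted in part (2), namely $(0:\dots:0:1)$, for $j=r-2$. ∎

## 7. Proof of Theorem C

As in Puig's proof for finite groups, we bound dimensions. The new ingredient is a line bundle on a projective family of subgroups. The openness argument in Step 1 follows [CN1].

By the Noether–Deuring theorem, extension of scalars is injective on $T(G)$. So we may assume that $k$ is algebraically closed. We may also assume $\Pi(G)\ne\emptyset$, since otherwise the stable category is zero.

The group algebras of the nontrivial elementary subgroups form a closed subset of a finite union of Grassmannians of $kG$. Indeed, they are the commutative Hopf subalgebras in which $p$-th powers vanish on the augmentation ideal.

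By de Jong's theorem [dJ], a finite disjoint union $S$ of smooth projective varieties maps onto this set. Let $\mathcal H\subseteq kG\otimes\mathcal O_S$ be the tautological bundle of Hopf algebras, with fibres $kH_s$. Since $kG$ is free over each $kH_s$, the sheaf $kG\otimes\mathcal O_S$ is locally free over $\mathcal H$.

**Step 1: restrictions.** The condition $M|_{H_s}\cong k\oplus(\text{free})$ says that a generator of the socle of $kH_s$ acts with rank at least $(\dim M-1)/|H_s|$. This is an open condition on $s$. Apply it to all $\Omega^nM$. By (D), the class of $M$ in the cyclic group $T(H_s)$ is then locally constant.

Let $T_0\subseteq T(G)$ consist of the classes that are trivial on every $H_s$. It suffices to test one point in each component of $S$. So $T(G)/T_0$ is finitely generated.

**Step 2: line bundles.** For $M\in T_0$, the $\mathcal H$-module $M\otimes\mathcal O_S$ is locally isomorphic to $\mathcal O_S\oplus\mathcal H^n$. To see this, lift a basis of the free summand at $s$. Near $s$ this gives a subbundle $\mathcal H^n$ whose quotient is a line bundle. The action on the quotient is trivial, since $S$ is reduced. The extension splits locally, because $\mathcal H$ is locally a Frobenius algebra.

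It follows that
$$\mathcal L_M=(M\otimes\mathcal O_S)^{\mathcal H}\big/\,\mathcal H^{\mathcal H}\cdot(M\otimes\mathcal O_S)$$
is a line bundle. For a $G$-module $Y$, put $\mathcal E^b(Y)=\mathcal Ext^b_{\mathcal H}(\mathcal O_S,Y\otimes\mathcal O_S)$, a coherent sheaf. The local decomposition shows that cup products induce isomorphisms
$$\mathcal L_M\otimes\mathcal L_{M'}\cong\mathcal L_{M\otimes M'},\qquad\mathcal E^b(Y)\otimes\mathcal L_M\cong\mathcal E^b(Y\otimes M)\quad(b>0). \tag{14}$$

Let $T_1=\{M\in T_0:\mathcal L_M\in\operatorname{Pic}^0(S)\}$. Then $T_0/T_1$ embeds in the Néron–Severi group of $S$, which is finitely generated. It remains to prove that $T_1$ is finite.

**Step 3: a generator.** Let $\mathcal A=\mathcal Hom_{\mathcal H}(kG\otimes\mathcal O_S,\mathcal O_S)$. This is a vector bundle with a $G$-action, whose fibres are the coinduced modules $\operatorname{Coind}_{H_s}^Gk$. Choose a vector bundle $\mathcal G$ that generates $D^b(\operatorname{coh}S)$ as a thick subcategory [Or]. Put
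$$R=R\Gamma(S,\mathcal A\otimes\mathcal G)\in D^b(kG).$$

Skyscraper sheaves lie in the thick subcategory generated by $\mathcal G$. So each $\operatorname{Coind}_{H_s}^Gk$ lies in the thick subcategory generated by $R$. The restriction of this module to $H_s$ has $k$ as a summand. By (S2) and (S3), $R$ therefore has full support.

Thick tensor ideals of the stable category of $G$ are classified by support [BIKP]. So the objects $Y\otimes R$, for $Y$ a module, together with the perfect complexes, generate $D^b(kG)$ as a thick subcategory.

**Step 4: the bound.** Call $C\in D^b(kG)$ *controlled* if, for each sufficiently large $n$,
$$\sup_{M\in T_1}\dim H^n(G,C\otimes M)<\infty.$$
The controlled objects form a thick subcategory containing the perfect complexes.

For a module $Y$, Shapiro's lemma and the tensor identity give a hypercohomology spectral sequence
$$H^a\big(S,\mathcal E^b(Y\otimes M)\otimes\mathcal G\big)\ \Longrightarrow\ H^{a+b}(G,Y\otimes R\otimes M).$$
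For $a+b>\dim S$, only terms with $b>0$ contribute. By (14), these are the groups $H^a(S,\mathcal E^b(Y)\otimes\mathcal G\otimes\mathcal L_M)$. Their dimensions are bounded independently of $M\in T_1$, by semicontinuity on the variety $\operatorname{Pic}^0(S)$. So $Y\otimes R$ is controlled. By Step 3, every object is controlled.

Hence there is $n>0$ such that, for every simple module $L$,
$$\dim\operatorname{Hom}_G(L,\Omega^{-n}M)=\dim\operatorname{Ext}^n_G(L,M)$$
is bounded on $T_1$. The modules $\Omega^{-n}M$ thus have socles of bounded dimension, so they have bounded dimension. There are only finitely many endotrivial modules of each dimension [CN2, Theorem 2.4]. So $T_1$ is finite. ∎

## References

[AP] J. F. Adams and S. B. Priddy, *Uniqueness of BSO*, Math. Proc. Cambridge Philos. Soc. 80 (1976).

[Ba] P. Balmer, *Supports and filtrations in algebraic geometry and modular representation theory*, Amer. J. Math. 129 (2007).

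[BC] D. J. Benson and J. F. Carlson, *Endotrivial modules for nilpotent restricted Lie algebras*, Arch. Math. 114 (2020).

[BIKP] D. Benson, S. B. Iyengar, H. Krause and J. Pevtsova, *Stratification for module categories of finite group schemes*, J. Amer. Math. Soc. 31 (2018).

[BR] P. Bhattacharya and N. Ricka, *The stable Picard group of $\mathcal A(2)$*, arXiv:1702.01493.

[CF] H. Chang and R. Farnsteiner, *Varieties of subalgebras and endotrivial modules*, arXiv:2209.02512.

[CN1] J. F. Carlson and D. K. Nakano, *Endotrivial modules for finite group schemes*, arXiv:0906.3145.

[CN2] J. F. Carlson and D. K. Nakano, *Endotrivial modules for finite group schemes II*, arXiv:1104.0226.

[CT1] J. F. Carlson and J. Thévenaz, *The classification of torsion endo-trivial modules*, Ann. of Math. 162 (2005); arXiv:0706.4081.

[CT2] J. F. Carlson and J. Thévenaz, *The classification of endo-trivial modules*, Invent. Math. 158 (2004).

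[Da] E. C. Dade, *Endo-permutation modules over $p$-groups, I, II*, Ann. of Math. 107, 108 (1978).

[dJ] A. J. de Jong, *Smoothness, semi-stability and alterations*, Publ. Math. IHÉS 83 (1996).

[FP1] E. M. Friedlander and J. Pevtsova, *Representation-theoretic support spaces for finite group schemes*, Amer. J. Math. 127 (2005).

[FP2] E. M. Friedlander and J. Pevtsova, *Π-supports for modules for finite group schemes*, Duke Math. J. 139 (2007).

[FS] E. M. Friedlander and A. Suslin, *Cohomology of finite group schemes over a field*, Invent. Math. 127 (1997).

[Ja] J. C. Jantzen, *Representations of Algebraic Groups*, 2nd ed., Amer. Math. Soc., 2003.

[Ma] J. P. May, *A general algebraic approach to Steenrod operations*, in Lecture Notes in Math. 168, Springer, 1970.

[Or] D. Orlov, *Remarks on generators and dimensions of triangulated categories*, Mosc. Math. J. 9 (2009).

[Pu] L. Puig, *Affirmative answer to a question of Feit*, J. Algebra 131 (1990).

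[PY] J. Pan and R. Yan, *The stable Picard group of $\mathcal A(n)$*, arXiv:2212.09985.
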